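\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Bh}{\dot B^{1/2}_{2,\infty}}

\begin{document}

\title[Endpoint regularity via two components or two entries]{Endpoint regularity for the Navier-Stokes equations via two velocity components or two gradient entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} We prove that the regularity theorem of Escauriaza, Seregin and \v{S}ver\'ak in $\R^3$ requires information on two scalar quantities only.

First, a smooth finite-energy solution cannot blow up while $(u_1,u_2)$ stays bounded in $L^3$, or while $(\partial_1u_1,\partial_2u_2)$ stays bounded in $L^{3/2}$. Nothing is assumed about the rest of the solution and no smallness is needed. This settles the endpoint cases of the criteria of Bae and Choe and of Penel and Pokorn\'y.

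Second, both statements are quantitative. Along a sequence of times tending to a blow-up time $T^*$, each of the two norms exceeds a power of $\log\log\log\frac1{T^*-t}$. The same holds in a range of larger critical Lorentz and Besov spaces.

The proof builds on the concentration method of Barker and Prange, in which a Type I bound and a count of scales at a single time play separate roles. We obtain the Type I bound from a subquadratic estimate for the energy flux through a given frequency, and we show that two diagonal entries of $\nabla u$ suffice to count the scales.

\vspace{0.3cm}
\noindent{\bf Keywords} Navier-Stokes equations, critical norms, anisotropic regularity criteria, quantitative estimates, Type I blow-up, energy flux.

\vspace{0.3cm}
\noindent{\bf Mathematics Subject Classification (2020)} 35B44, 35B65, 35Q30, 76D05

\section{Introduction}

We study the incompressible Navier-Stokes system
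\begin{equation}\label{e.nse}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla\pi=0,\quad\nabla\cdot u=0,\quad u(\cdot,0)=u_0\quad\mbox{in}\quad\R^3\times(0,T).
\end{equation}
If $u$ is a solution, then so is $\lambda u(\lambda x,\lambda^2t)$, and norms left unchanged by this transformation are called critical. Leray \cite{Leray} showed that a classical solution\footnote{By a classical solution on a time interval $I$ we mean one that belongs to $C(I;H^m(\R^3))$ for every $m$. It blows up at $T^*<\infty$ if $[0,T^*)$ is its maximal interval of existence. Divergence-free Schwartz data generate classical solutions.} which blows up at $T^*$ satisfies
\begin{equation}\label{e.leray}
\|u(\cdot,t)\|_{L^\infty}\geq c\,(T^*-t)^{-\frac12}.
\end{equation}
The Ladyzhenskaya-Prodi-Serrin criterion excludes blow-up when $u\in L^s_tL^r_x$ with $\frac2s+\frac3r=1$ and $r>3$. The endpoint $L^\infty_tL^3_x$ is of a different nature, because this norm does not become small on short time intervals. It was reached by Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS} through backward uniqueness. Tao \cite{Tao} later made their theorem effective, with a triple logarithmic lower bound for the $L^3$ norm along a sequence of times.

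Away from the endpoint, it has long been known that a part of the solution is enough. Write
$$u_h:=(u_1,u_2),\qquad\Gamma u:=(\partial_1u_1,\partial_2u_2).$$
Bae and Choe \cite{BC} (see also \cite{BdV}) proved regularity under the condition
\begin{equation}\label{e.BC}
u_h\in L^s_tL^r_x,\qquad\tfrac2s+\tfrac3r=1,\quad r>3,
\end{equation}
and Penel and Pokorn\'y \cite{PP} under the condition
\begin{equation}\label{e.PP}
\Gamma u\in L^s_tL^r_x,\qquad\tfrac2s+\tfrac3r=2,\quad r>\tfrac32.
\end{equation}
The proofs rest on Gronwall's lemma, and for $s=\infty$ such arguments apply only to small norms. To our knowledge, the cases $u_h\in L^\infty_tL^3_x$ and $\Gamma u\in L^\infty_tL^{3/2}_x$ have remained open. Our first theorem settles both, with a rate of the form obtained in \cite{Tao} for the whole velocity field.

\begin{theorem}[rate of blow-up, two components or two entries]\label{theo.rate}
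There is a universal constant $c>0$ such that every classical solution to \eqref{e.nse} which blows up at $T^*$ satisfies
\begin{equation}\label{e.rate}
\limsup_{t\uparrow T^*}\frac{\|u_h(\cdot,t)\|_{L^3}}{\big(\log\log\log\frac1{T^*-t}\big)^c}=\infty
\quad\mbox{and}\quad
\limsup_{t\uparrow T^*}\frac{\|\Gamma u(\cdot,t)\|_{L^{3/2}}}{\big(\log\log\log\frac1{T^*-t}\big)^c}=\infty.
\end{equation}
\end{theorem}

The proof, given in Subsection \ref{sec.proofmain}, applies to weaker norms. For the rest of the paper we fix one of the following two cases, together with an exponent $p$, and for $1\leq q\leq\infty$ we set
\begin{align}
\cN_q(u)&:=\|u_h\|_{\dot B^{-1+3/p}_{p,q}},&&3<p<\infty,\tag{V}\\
\cN_q(u)&:=\|\Gamma u\|_{\dot B^{-2+3/p}_{p,q}},&&\tfrac32<p<2.\tag{G}
\end{align}
By \eqref{e.embed}, we have $\cN_q(u)\lesssim\|u_h\|_{L^{3,q}}$ in case (V) and $\cN_q(u)\lesssim\|\Gamma u\|_{L^{3/2,q}}$ in case (G). We will show that \eqref{e.rate} holds with $\cN_q(u(\cdot,t))$ in the numerator, for every $q<\infty$ and some $c=c(p)>0$. This follows from our second theorem, where only the weakest norm $\cN_\infty$ is assumed to be bounded in time.

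\begin{theorem}[quantitative regularity from partial information]\label{theo.quant}
There is a constant $C=C(p)$ with the following property. Let $M\geq2$ and let $u$ be a classical solution to \eqref{e.nse} on $[0,T)$ such that
\begin{equation}\label{e.hyp}
\|u_0\|_{\Bh}+\sup_{0\leq t<T}\cN_\infty(u(\cdot,t))\leq M.
\end{equation}
Then for all $t\in(0,T)$ and all $q\in[1,\infty)$,
\begin{equation}\label{e.typeI}
\|u(\cdot,t)\|_{L^{3,\infty}}+\|u(\cdot,t)\|_{\Bh}\leq M^C
\end{equation}
and
\begin{equation}\label{e.quant}
\log\big(e+t^{\frac12}\|u(\cdot,t)\|_{L^\infty}\big)\leq\exp\big(q\exp(M^C)\big)\Big(1+\|\Gamma u(\cdot,t)\|^q_{\dot B^{-2}_{\infty,q}}\Big).
\end{equation}
\end{theorem}

The last norm in \eqref{e.quant} is taken at the time $t$ only. Hence a uniform bound on $\cN_\infty$ forces a single logarithmic rate, valid at every time.

\begin{corollary}[rate of blow-up, partial Type I bound]\label{cor.log}
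Let $u$ be a classical solution which blows up at $T^*$ and satisfies \eqref{e.hyp} with $T=T^*$ and $M\geq2$. Then, for some $C=C(p)$ and all $t\in(0,T^*)$,
\begin{equation*}
1+\min\bigg(\int_{\R^3}|u_h(x,t)|^3dx,\ \int_{\R^3}|\Gamma u(x,t)|^{\frac32}dx\bigg)\geq\frac{\log\big(\frac{T^*}{T^*-t}\big)}{\exp(\exp(M^C))}.
\end{equation*}
\end{corollary}

\subsubsection*{Further applications}
In Section \ref{sec.further} we derive (i) the corresponding regularity criteria for weak solutions, (ii) an endpoint criterion involving $\partial_3u_3$ and one component of the vorticity, and (iii) an effective lower bound for the high frequencies of $\Gamma u$ at the blow-up time itself.

\subsection{Comparison to earlier work and new ingredients}
The theorem of \cite{ESS} has been extended to Lorentz spaces \cite{Phuc} and to Besov spaces \cite{GKP,AB}. Quantitative versions following \cite{Tao} include \cite{BP,Pal,FHW,HNNZ,Bar,BPop}. These results all assume a critical bound on the whole velocity field.

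The closest results to Theorem \ref{theo.rate} that we know of are due to Wang and Zhang \cite{WZ14,WZ17}. They impose an $L^3$ or non-endpoint Besov bound on some components only, but require the remaining ones to be bounded in the critical space $BMO^{-1}$. In \cite{WZ17} there is also a $VMO^{-1}$ condition at the final time. A scale-invariant control of all of $u$ is thus part of their hypotheses, and their conclusions are qualitative.

No such control follows from our hypotheses at a fixed time. Indeed, for $0\neq\psi\in C_c^\infty(\R^3)$ consider the divergence-free jets
\begin{equation}\label{e.jet}
v^\ep(x):=\ep^{-\frac14}\big(-\ep\,\partial_3\psi,\,0,\,\partial_1\psi\big)(x_1,x_2,\ep x_3).
\end{equation}
As $\ep\to0$, both $\|v^\ep_h\|_{L^3}$ and $\|\Gamma v^\ep\|_{L^{3/2}}$ tend to zero, while $v^\ep$ is unbounded even in $\dot B^{-1}_{\infty,\infty}$. Adding jets along the other two axes, one sees that $\|\Gamma u\|_{L^{3/2}}$ controls none of $u_1,u_2,u_3$ in that space.

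We are not able to bound $u$ in $L^\infty_tL^3_x$ directly, so \cite{ESS} and \cite{Tao} do not apply. We use instead the central idea of Barker and Prange \cite{BP}. Under a Type I bound in $L^\infty_tL^{3,\infty}_x$, they propagate a concentration of vorticity backward in time, by means of the local smoothing of Jia and \v{S}ver\'ak \cite{JS}. Tao's Carleman inequalities then show that each larger scale leaves a definite amount of $L^3$ norm at the final time. So the $L^3$ norm is needed at one time only, where it serves to count scales. The resulting estimate is recalled in Proposition \ref{prop.BP}. This division of labour leads to the following question.

\begin{itemize}
\item[] \textbf{Goal:} Can both the Type I bound and the count of scales be extracted from $u_h$ alone, or from $\Gamma u$ alone?
\end{itemize}

We answer it in three steps.

\begin{itemize}
\item[] \textbf{1) A subquadratic bound for the energy flux (Proposition \ref{prop.flux}).} Let $B$ be the size of $u$ in $\Bh$. The energy flux through the unit frequency is cubic in $u$, whereas dissipation is quadratic. We show that, once $\cN_\infty(u)$ is bounded, the flux is at most a constant times $B^{-\gamma}$ times a quadratic quantity, with $\gamma>0$. Heuristically, the large part of $u$ consists of long jets such as \eqref{e.jet}. Parallel jets hardly interact, and transversal jets overlap only on a small part of their length.
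\item[] \textbf{2) A Type I bound for the whole field (Proposition \ref{prop.typeI}).} For large $B$, dissipation dominates the flux at every frequency. This yields \eqref{e.typeI}.
\item[] \textbf{3) Conclusion: summing the scales (Proposition \ref{prop.sum}).} Suppose that $J$ dyadic scales lie between $\|u(\cdot,t)\|_{L^\infty}^{-1}$ and $t^{1/2}$. By \cite{BP}, the local integral of $|u(\cdot,t)|^3$ is at least of order $J$. We show that it is at most of order $J^{1-\frac1{3q}}$ when $\Gamma u(\cdot,t)$ is bounded in $\dot B^{-2}_{\infty,q}$. Comparing the two bounds $J$.
\end{itemize}

Some of our tools are borrowed. The frequency-localized energy flux comes from work on Onsager's conjecture \cite{CET,CCFS}, and its expression through increments is the identity of Duchon and Robert \cite{DR}. The slicing argument in Lemma \ref{lem.bilinear} is the one behind Ladyzhenskaya's inequality. Scale-invariant energy bounds were derived from a Besov bound on the whole field by Seregin and Zhou \cite{SZ}.

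\subsection{Final remarks}
\subsubsection{On the form of the estimates}
The fields \eqref{e.jet} show that \eqref{e.typeI} fails if the norm of $u_0$ is dropped from \eqref{e.hyp}. The logarithm in Corollary \ref{cor.log} is the rate predicted by scaling: if $|\nabla^ju|\lesssim(|x|+\sqrt{T^*-t})^{-1-j}$ for $j=0,1$, then both integrals, taken over the unit ball, grow at most logarithmically.

\subsubsection{What is not proved}
Without a bound on $\cN_\infty$, we do not show that the norms in \eqref{e.rate} tend to infinity along every sequence of times. Nor do we reach the endpoint cases of the criteria involving one velocity component \cite{CZ,CW}, two vorticity components \cite{CC} or one directional derivative \cite{KZ}. Those quantities vanish on all planar flows, whose energy flux is genuinely cubic, so that Step 1 breaks down.

\subsection{Outline of the paper}
Section \ref{sec.2} states the two main estimates and deduces the results above from them. The estimates are proved in Section \ref{sec.3}, and Section \ref{sec.further} gives the applications. Sections \ref{sec.flux} and \ref{sec.aniso} contain the tools, which are inequalities for functions of $x$ and do not use the equation. The two appendices record standard embeddings and the results quoted from \cite{BP}.

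\subsection{Notations}
\subsubsection{Constants}
The letter $C$ and the symbol $\lesssim$ refer to constants that depend at most on $p$, and $C$ may change from line to line. We write $\|\cdot\|_r$ for the norm of $L^r(\R^3)$, $r'$ for the conjugate exponent of $r$, and $B_x(R)$ for the ball of centre $x$ and radius $R$. We put $H^\infty:=\bigcap_mH^m(\R^3)$. Repeated indices are \emph{not} summed.

\subsubsection{Littlewood-Paley projections and Besov spaces}
Fix a smooth radial function $0\leq\varphi\leq1$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. The letters $N$ and $K$ denote elements of $2^{\mathbb Z}$. Let $P_{\leq N}$ be the Fourier multiplier with symbol $\varphi(\xi/N)$, and let $P_{>N}:=I-P_{\leq N}$ and $P_N:=P_{\leq N}-P_{\leq N/2}$. The function $f_N:=P_Nf$ has Fourier support in $\{N/2\leq|\xi|\leq2N\}$. We set
$$\|f\|_{\dot B^s_{r,q}}:=\big\|\big(N^s\|f_N\|_r\big)_N\big\|_{\ell^q}.$$
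Let $m:=\max(p,4)$. In both cases (V) and (G), Bernstein's inequality gives
\begin{equation}\label{e.chain}
\|\Gamma u\|_{\dot B^{-2}_{\infty,q}}\lesssim\|\Gamma u\|_{\dot B^{-2+3/m}_{m,q}}\lesssim\cN_q(u).
\end{equation}
If $u$ is divergence-free, every bound on $\Gamma u$ also holds, up to a constant, for $\partial_3u_3=-\partial_1u_1-\partial_2u_2$. We use this without further comment.

\subsubsection{Energy, dissipation and flux above a frequency}
We define
\begin{gather*}
E_N(u):=\int_{\R^3}u\cdot P_{>N}u\,dx,\qquad D_N(u):=\int_{\R^3}\nabla u:\nabla P_{>N}u\,dx,\\
\Pi_N(u):=-\sum_{i,j=1}^3\int_{\R^3}u_iu_j\,\partial_jP_{\leq N}u_i\,dx.
\end{gather*}
The symbol of $P_{>N}$ takes values in $[0,1]$, vanishes for $|\xi|\leq N$ and equals $1$ for $|\xi|\geq2N$. Hence $D_N\geq N^2E_N$ and $E_N(u)\geq\|P_{4N}u\|_2^2$. Moreover, for a universal $C_1\geq1$,
\begin{equation}\label{e.equiv}
\tfrac14\|u\|^2_{\Bh}\leq\sup_NNE_N(u)\leq C_1\|u\|^2_{\Bh}.
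\end{equation}

\section{Main quantitative estimates}\label{sec.2}

\subsection{The Type I bound and the summation of scales}

\begin{proposition}[main estimate, Type I bound]\label{prop.typeI}
There exists $\gamma=\gamma(p)>0$ such that the following is true. Let $A\geq1$ and let $u$ be a classical solution to \eqref{e.nse} on $[0,T)$ with $\cN_\infty(u(\cdot,t))\leq A$ for all $t$. Then
$$\sup_{0\leq t<T}\|u(\cdot,t)\|_{\Bh}\lesssim\|u_0\|_{\Bh}+A^{1+\frac1\gamma}.$$
\end{proposition}

The value of $\gamma$ is given in \eqref{e.gamma}. It equals $\frac16$ for $p=4$ in case (V) and for $p=\frac{14}9$ in case (G). So a bound $A\geq1$ on $\|u_h\|_{L^\infty_tL^{3,\infty}_x}$ or on $\|\Gamma u\|_{L^\infty_tL^{3/2,\infty}_x}$ gives $\|u\|_{L^\infty_tL^{3,\infty}_x}\lesssim\|u_0\|_{\Bh}+A^7$.

\begin{proposition}[main estimate, summation of scales]\label{prop.sum}
Let $B\geq1$ and let $v\in H^\infty$ be divergence-free with $\|v\|_{\Bh}\leq B$. Let $R>0$ and $J:=\log(e+R\|v\|_\infty)$. Then for all $x_0\in\R^3$ and $q\in[1,\infty)$,
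\begin{equation}\label{e.sum}
\int_{B_{x_0}(R)}|v|^3\,dx\lesssim B^3\Big(1+J^{1-\frac1{3q}}\|\Gamma v\|^{\frac13}_{\dot B^{-2}_{\infty,q}}\Big),
\end{equation}
with a universal implicit constant.
\end{proposition}

\subsection{Proofs of the main results}\label{sec.proofmain}

\begin{proof}[Proof of Theorem \ref{theo.quant}]
Since $M\geq2$, multiplicative constants can be absorbed into powers of $M$. Estimate \eqref{e.typeI} therefore follows from Proposition \ref{prop.typeI} and \eqref{e.weak}.

Choose $L=M^C$ larger than both the right-hand side of \eqref{e.typeI} and the constant $L_0$ of Proposition \ref{prop.BP}. Fix $t\in(0,T)$ and put
$$R:=\exp(L^{1023})\,t^{\frac12},\qquad J:=\log\big(e+R\|u(\cdot,t)\|_\infty\big),\qquad S:=\|\Gamma u(\cdot,t)\|_{\dot B^{-2}_{\infty,q}}.$$
We take the supremum over $x_0$ in \eqref{e.BP} and then the logarithm. This gives
\begin{align*}
J&\leq L^{1023}+\log\big(e+t^{\frac12}\|u(\cdot,t)\|_\infty\big)\\
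&\leq\exp(\exp(M^C))\Big(1+\sup_{x_0}\int_{B_{x_0}(R)}|u(x,t)|^3dx\Big).
\end{align*}
Inserting \eqref{e.sum} with $B=L$ and increasing $C$, we find
$$J\leq\Lambda\big(1+J^{1-\frac1{3q}}S^{\frac13}\big),\qquad\Lambda:=\exp(\exp(M^C)).$$
Thus either $J\leq2\Lambda$, or $J^{\frac1{3q}}\leq2\Lambda S^{\frac13}$. In both cases $J\leq(2\Lambda)^{3q}(1+S^q)$. Since $R\geq t^{1/2}$, this proves \eqref{e.quant} after a further increase of $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.log}]
Leray's bound \eqref{e.leray} implies
\begin{equation}\label{e.logleray}
\log\big(e+t^{\frac12}\|u(\cdot,t)\|_\infty\big)\gtrsim\log\Big(1+\frac t{T^*-t}\Big)=\log\Big(\frac{T^*}{T^*-t}\Big).
\end{equation}
By \eqref{e.embed}, $\|\Gamma u\|_{\dot B^{-2}_{\infty,3}}\lesssim\|u_h\|_3$ and $\|\Gamma u\|_{\dot B^{-2}_{\infty,3/2}}\lesssim\|\Gamma u\|_{3/2}$. It remains to apply \eqref{e.quant} with $q=3$ and with $q=\frac32$.
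\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.rate}]
We prove the statement for $\cN_q$ with $q<\infty$. By \eqref{e.embed}, the two claims in \eqref{e.rate} then follow from the choices $(p,q)=(4,3)$ in case (V) and $(p,q)=(\frac{14}9,\frac32)$ in case (G).

Let $C$ be the constant of Theorem \ref{theo.quant}, let $c:=\frac1{2C}$, and write $\sigma(t):=\log\log\log\frac1{T^*-t}$. Suppose that the upper limit of $\cN_q(u(\cdot,t))/\sigma(t)^c$ is finite. After moving the initial time close to $T^*$, we may assume that $\sigma\geq1$ on $[0,T^*)$ and that, for some $A\geq2$,
$$\|u_0\|_{\Bh}+\sup_{0\leq s\leq t}\cN_q(u(\cdot,s))\leq A\sigma(t)^c\qquad\mbox{for all }t<T^*.$$
Recall that $\cN_\infty\leq\cN_q$. We apply Theorem \ref{theo.quant} on an interval slightly longer than $[0,t]$, with $M=2A\sigma(t)^c$. Together with \eqref{e.chain} and \eqref{e.logleray}, it yields
$$\log\Big(\frac{T^*}{T^*-t}\Big)\leq C(p,q,A)\,\sigma(t)^{cq}\exp\Big(q\exp\big((2A)^C\sigma(t)^{\frac12}\big)\Big).$$
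As $t\uparrow T^*$, the left-hand side is asymptotic to $\exp(\exp(\sigma(t)))$, which grows faster than the right-hand side. This is a contradiction.
\end{proof}

\section{Proofs of the main quantitative estimates}\label{sec.3}

\subsection{Proof of the Type I bound}
Here we derive Proposition \ref{prop.typeI} from the flux estimate of Proposition \ref{prop.flux}, whose constants are $C_0\geq1$ and $\gamma$. Let $b(t):=\|u(\cdot,t)\|_{\Bh}$. This function is continuous because $u\in C([0,T);H^1)$. Set
$$B:=4C_1^{\frac12}b(0)+A(32C_0A)^{\frac1\gamma}.$$
Then $B\geq A$, $b(0)<B$ and $C_0A(A/B)^\gamma\leq\frac1{32}$.

\smallskip
\noindent{\bf Step 1: energy balance above a frequency.} We pair \eqref{e.nse} with the divergence-free field $P_{>N}u=u-P_{\leq N}u$. The pressure drops out and $\int(u\cdot\nabla u)\cdot u\,dx=0$. After an integration by parts,
\begin{equation}\label{e.balance}
\frac12\frac d{dt}E_N(u)+D_N(u)=\Pi_N(u).
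\end{equation}

\smallskip
\noindent{\bf Step 2: continuity argument.} Assume that $b\leq B$ on an interval $[0,t_1]$. There, Proposition \ref{prop.flux} gives $|\Pi_N|\leq\frac1{32}(NB^2+D_N)$. Since $D_N\geq N^2E_N$, identity \eqref{e.balance} implies
$$\frac d{dt}E_N+N^2E_N\leq\frac1{16}NB^2.$$
Consequently, for all $N$ and all $t\in[0,t_1]$,
$$NE_N(u(\cdot,t))\leq NE_N(u_0)+\frac{B^2}{16}\leq C_1b(0)^2+\frac{B^2}{16}\leq\frac{B^2}8.$$
By \eqref{e.equiv}, $b^2\leq B^2/2$ on $[0,t_1]$. Hence $b$ never reaches the value $B$, and Proposition \ref{prop.typeI} follows.\qed

\subsection{Proof of the summation estimate}
We turn to Proposition \ref{prop.sum}. Let $N_-\leq N_+$ be the dyadic numbers determined by
$$1\leq RN_-<2,\qquad e^J\leq RN_+<2e^J.$$
Then $N_+\geq\|v\|_\infty$, and the set $\mathcal K:=\{K:N_-<K\leq N_+\}$ has at most $CJ$ elements. We decompose
$$v=P_{\leq N_-}v+\sum_{K\in\mathcal K}v_K+P_{>N_+}v.$$

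\smallskip
\noindent{\bf Step 1: the outer frequencies.} Bernstein's inequality gives $\|v_K\|_\infty\lesssim KB$. Hence $\|P_{\leq N_-}v\|_\infty\lesssim B/R$, and the integral of $|P_{\leq N_-}v|^3$ over $B_{x_0}(R)$ is at most $CB^3$. For the high frequencies,
$$\|P_{>N_+}v\|_3^3\leq\|P_{>N_+}v\|_\infty\|P_{>N_+}v\|_2^2\lesssim\|v\|_\infty B^2N_+^{-1}\leq B^2.$$

\smallskip
\noindent{\bf Step 2: the intermediate frequencies.} We expand the cube and place the lowest frequency in $L^\infty$. With all frequencies ranging over $\mathcal K$,
$$\Big\|\sum_Kv_K\Big\|_3^3\leq6\sum_{K\leq K'\leq K''}\|v_K\|_\infty\|v_{K'}\|_2\|v_{K''}\|_2\lesssim B^2\sum_KK^{-1}\|v_K\|_\infty.$$
Let $\ep_K:=K^{-2}\|P_K\Gamma v\|_\infty$. By Lemma \ref{lem.bernstein}, $K^{-1}\|v_K\|_\infty\lesssim B^{2/3}\ep_K^{1/3}$. H\"older's inequality gives
$$\sum_{K\in\mathcal K}\ep_K^{\frac13}\lesssim J^{1-\frac1{3q}}\Big(\sum_K\ep_K^q\Big)^{\frac1{3q}}=J^{1-\frac1{3q}}\|\Gamma v\|_{\dot B^{-2}_{\infty,q}}^{\frac13}.$$
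As $B\geq1$, the two steps together prove \eqref{e.sum}.\qed

\section{Further applications}\label{sec.further}

\subsection{Regularity criteria for weak solutions}

\begin{corollary}
Let $u$ be a Leray-Hopf solution on $\R^3\times(0,T)$ which satisfies the energy inequality from almost every initial time. Assume that $\cN_q(u)\in L^\infty(0,T)$ for some $q<\infty$. Then $u$ is smooth on $\R^3\times(0,T]$. This applies in particular if $u_h\in L^\infty_tL^{3,q}_x$ or $\Gamma u\in L^\infty_tL^{3/2,q}_x$ with $q<\infty$.
\end{corollary}

\begin{proof}
For almost every $t_1\in(0,T)$, we have $u(\cdot,t_1)\in H^1$ and the energy inequality holds from $t_1$. The strong solution issued from $u(\cdot,t_1)$ is classical on its maximal interval $(t_1,T^*)$. By weak-strong uniqueness it coincides with $u$ up to the time $\min(T,T^*)$. By lower semicontinuity, the bound on $\cN_q$ holds at every time of that interval. Theorem \ref{theo.rate}, in the form proved for $\cN_q$, then shows that $T^*>T$. Finally, $t_1$ can be taken arbitrarily small.
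\end{proof}

\subsection{One vorticity component and one gradient entry}
The unknowns $\omega_3=\partial_1u_2-\partial_2u_1$ and $\partial_3u_3$ are those on which the analysis of Chemin and Zhang \cite{CZ} is based.

\begin{corollary}
The second claim in \eqref{e.rate} remains true when $\Gamma u$ is replaced by $(\omega_3,\partial_3u_3)$.
\end{corollary}

\begin{proof}
On each horizontal plane, $u_h$ has curl $\omega_3$ and divergence $-\partial_3u_3$. We apply the Calder\'on-Zygmund inequality in $\R^2$ and integrate in $x_3$. This gives $\|\Gamma u\|_{3/2}\lesssim\|\omega_3\|_{3/2}+\|\partial_3u_3\|_{3/2}$.
\end{proof}

\subsection{An effective lower bound at the blow-up time}
A classical solution on $[0,T^*)$ has a weak limit in $L^2$ as $t\uparrow T^*$, which we denote by $u(\cdot,T^*)$.

\begin{proposition}
Under the assumptions of Corollary \ref{cor.log}, there is $C=C(p)$ such that
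$$\limsup_{K\to\infty}K^{-2}\|P_K\Gamma u(\cdot,T^*)\|_\infty\geq\exp(-\exp(M^C)).$$
\end{proposition}

\begin{proof}
Let $L$ be as in the proof of Theorem \ref{theo.quant} and let $v:=u(\cdot,T^*)$. By weak lower semicontinuity, $\|v\|_{\Bh}\leq L$. Let $\delta$ be any number larger than the upper limit in the statement. For $N$ large, Lemma \ref{lem.bernstein} gives $\|P_{>N}v\|_{\dot B^{-1}_{\infty,\infty}}\lesssim\delta^{1/3}L^{2/3}$. Hence $\|P_{>N}v\|_{L^{3,\infty}}\lesssim\delta^{1/9}L^{8/9}$ by \eqref{e.weak}. Since $P_{\leq N}v$ is bounded, for every $x_0$ we obtain
$$\limsup_{r\to0}\|v\|_{L^{3,\infty}(B_{x_0}(r))}\lesssim\delta^{\frac19}L^{\frac89}.$$
By $\ep$-regularity \cite{CKN}, a finite-energy solution is bounded outside a large ball for times near $T^*$. So there is a singular point $(x_0,T^*)$. At that point, Proposition \ref{prop.BPfinal} gives $\delta^{1/9}L^{8/9}\gtrsim\exp(-\exp(L^{1023}))$, and the claim follows.
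\end{proof}

\section{Main tool 1: a subquadratic bound for the energy flux}\label{sec.flux}

This section contains the main new estimate of the paper. Recall that $m=\max(p,4)$. In case (G), let $\alpha:=3-\frac2p$, so that $\frac53<\alpha<2$. We define
\begin{equation}\label{e.gamma}
\gamma:=\frac2{3m}\ \mbox{ in case (V)},\qquad\gamma:=\min\Big(\frac16,\frac2\alpha-1\Big)\ \mbox{ in case (G)}.
\end{equation}

\begin{proposition}[flux estimate]\label{prop.flux}
There exists $C_0=C_0(p)\geq1$ such that the following is true. Let $0<A\leq B$ and let $u\in H^\infty$ be divergence-free, with $\cN_\infty(u)\leq A$ and $\|u\|_{\Bh}\leq B$. Then for every $N$,
\begin{equation}\label{e.flux}
|\Pi_N(u)|\leq C_0A\Big(\frac AB\Big)^\gamma\big(NB^2+D_N(u)\big).
\end{equation}
\end{proposition}

\begin{proof}
The field $v(x):=N^{-1}u(x/N)$ satisfies the same hypotheses as $u$. Moreover $\Pi_N(u)=N\Pi_1(v)$ and $D_N(u)=ND_1(v)$. We may therefore take $N=1$. Put
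$$\eta:=(A/B)^{\frac13}\leq1,\qquad Z:=(B^2+D_1(u))^{\frac12},\qquad w:=P_{\leq1}u,\qquad a:=P_{\leq8}u.$$
For $r>2$, define $\tilde r$ by $\frac1r+\frac1{\tilde r}=\frac12$. Note that $1-\frac2{\tilde r}=\frac2r$.

\smallskip
\noindent{\bf Step 1: bounds on the frequency pieces.} By \eqref{e.chain} and Lemma \ref{lem.bernstein}, we have $\|u_K\|_\infty\lesssim K\eta B$ for all $K$. Also $\|u_K\|_2\leq K^{-1/2}B$. Summing over $K\leq8$ gives $\|\nabla a\|_2\lesssim B$ and $\|\nabla a\|_\infty\lesssim\eta B$, and the same bounds hold for $w$. By interpolation,
\begin{equation}\label{e.low}
\|\nabla a\|_r+\|\nabla w\|_r\lesssim\eta^{1-\frac2r}B,\qquad2\leq r\leq\infty.
\end{equation}
If $K\geq4$, the symbol of $P_{>1}$ equals $1$ on the Fourier support of $u_K$, so that $\|u_K\|_2\leq2Z/K$. Interpolating again,
\begin{equation}\label{e.high}
\|u_K\|_r\lesssim\eta^{1-\frac2r}ZK^{1-\frac4r},\qquad K\geq4,\quad2\leq r\leq\infty.
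\end{equation}
Finally, \eqref{e.chain} gives for $j=1,2,3$
\begin{equation}\label{e.diag}
\|\partial_ja_j\|_m+\|\partial_jw_j\|_m\lesssim\sum_{K\leq8}K^{2-\frac3m}A\lesssim A.
\end{equation}

\smallskip
\noindent{\bf Step 2: decomposition of the flux.} We have $P_{\leq1}a=w$. The difference $u\otimes u-a\otimes a$ is the sum of $u_K\otimes u_{K'}$ over the pairs with $\max(K,K')\geq16$. Since $w$ has Fourier support in $\{|\xi|\leq2\}$, such a term is orthogonal to $\nabla w$ unless $\frac14\leq K/K'\leq4$. Let $\mathcal H$ be the set of pairs satisfying both conditions, and note that $K,K'\geq4$ on $\mathcal H$. Then
$$\Pi_1(u)=\Pi_1(a)-\sum_{i,j}H_{ij},\qquad H_{ij}:=\sum_{(K,K')\in\mathcal H}\int(P_Ku_i)(P_{K'}u_j)\,\partial_jw_i\,dx.$$

Let $k$ be the convolution kernel of $P_{\leq1}$, which is an even Schwartz function. Write $\delta_yf(x):=f(x+y)-f(x)$. As in \cite{D R}, we claim that
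\begin{equation}\label{e.DR}
\Pi_1(a)=\frac14\sum_{i,j}F_{ij},\qquad F_{ij}:=\int\partial_jk(y)\int\delta_ya_j\,(\delta_ya_i)^2\,dx\,dy.
\end{equation}
To see this, let $a^\pm(x):=a(x\pm y)$. Expanding the product and translating, we get
$$\int\delta_ya_j(\delta_ya_i)^2dx=\int\big((a_j^+-a_j^-)a_i^2+2a_ia_j(a_i^+-a_i^-)\big)dx.$$
Now $\int\partial_jk(y)f(x\pm y)\,dy=\mp\partial_jP_{\leq1}f(x)$, and hence
$$F_{ij}=-2\int a_i^2\,\partial_jw_j\,dx-4\int a_ia_j\,\partial_jw_i\,dx.$$
The first term disappears after summation in $j$, which proves \eqref{e.DR}.

It remains to show that each $F_{ij}$ and each $H_{ij}$ is bounded by $CA(A/B)^\gamma Z^2$. We use repeatedly that $\|\delta_yf\|_r\leq|y|\|\nabla f\|_r$ and that $k$ decays rapidly.

\smallskip
\noindent{\bf Step 3: the diagonal terms.} An integration by parts in $y_j$ gives
$$F_{jj}=-3\int k(y)\int(\delta_ya_j)^2(x)\,\partial_ja_j(x+y)\,dx\,dy.$$
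By H\"older's inequality, \eqref{e.low} and \eqref{e.diag},
$$|F_{jj}|\lesssim\|\nabla a\|_2\|\nabla a\|_{\tilde m}\|\partial_ja_j\|_m\lesssim A\eta^{\frac2m}B^2.$$
Similarly, by \eqref{e.high} and because $m>2$,
$$|H_{jj}|\leq\sum_{\mathcal H}\|u_K\|_2\|u_{K'}\|_{\tilde m}\|\partial_jw_j\|_m\lesssim A\eta^{\frac2m}Z^2\sum_{K\geq4}K^{\frac4m-2}\lesssim A\eta^{\frac2m}Z^2.$$
These bounds suffice, since $\eta^{2/m}\leq(A/B)^\gamma$ in both cases.

\smallskip
\noindent{\bf Step 4: the off-diagonal terms in case (V).} If $i\neq j$, at least one of $i,j$ belongs to $\{1,2\}$. We place the corresponding factor in $L^p$. As $\|\nabla a_h\|_p\lesssim\sum_{K\leq8}K^{2-3/p}A\lesssim A$, we obtain
$$|F_{ij}|\lesssim\|\nabla a_h\|_p\|\nabla a\|_2\|\nabla a\|_{\tilde p}\lesssim A\eta^{\frac2p}B^2.$$
Likewise, since $\mathcal H$ is symmetric,
$$|H_{ij}|\lesssim\sum_{\mathcal H}\|P_Ku_h\|_p\|u_{K'}\|_2\|\nabla w\|_{\tilde p}\lesssim A\eta^{\frac2p}ZB\sum_{K\geq4}K^{-\frac3p}\lesssim A\eta^{\frac2p}Z^2.$$
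Since $p\leq m$, we have $\eta^{2/p}\leq(A/B)^\gamma$. This completes case (V).

\smallskip
\noindent{\bf Step 5: the off-diagonal terms in case (G).} Let $i\neq j$. None of the factors is now controlled by $A$, and we rely on Lemma \ref{lem.bilinear}.

First take $f=\delta_ya_i$ and $g=\delta_ya_j$. These functions have Fourier support in $\{|\xi|\leq16\}$. Since $\alpha'>2$, estimate \eqref{e.low} gives
$$\|f\|_2+\|g\|_2+\|f\|_{\alpha'}\lesssim|y|B.$$
Since $p>\frac32$, we also have
$$\|\partial_if\|_p+\|\partial_jg\|_p\lesssim\sum_{K\leq8}K^{2-\frac3p}A\lesssim A.$$
By Lemma \ref{lem.bilinear},
$$\int|g||f|^2dx\leq\|fg\|_\alpha\|f\|_{\alpha'}\lesssim A^{\frac2\alpha}(|y|B)^{3-\frac2\alpha}.$$
Therefore $|F_{ij}|\lesssim A(A/B)^{\frac2\alpha-1}B^2$.

Next take $f=P_Ku_i$ and $g=P_{K'}u_j$ with $(K,K')\in\mathcal H$. Lemma \ref{lem.bilinear} with $R=8K$ gives
$$\|fg\|_\alpha\lesssim K^{\frac1\alpha}\Big(\frac ZK\Big)^{2-\frac2\alpha}\big(AK^{2-\frac3p}\big)^{\frac2\alpha}=A^{\frac2\alpha}Z^{2-\frac2\alpha}K^{1-\frac2\alpha},$$
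where we used $7-\frac6p=3\alpha-2$. The last exponent is negative because $\alpha<2$. We sum over $\mathcal H$, and use $\|\nabla w\|_{\alpha'}\lesssim B$ and $Z\geq B$ to conclude that
$$|H_{ij}|\lesssim A^{\frac2\alpha}Z^{2-\frac2\alpha}B\leq A\Big(\frac AB\Big)^{\frac2\alpha-1}Z^2.$$
This completes case (G) and the proof of \eqref{e.flux}.
\end{proof}

\section{Main tool 2: anisotropic inequalities}\label{sec.aniso}

We need Bernstein's inequality in a subset of the variables. Write $x=(x',x'')\in\R^n\times\R^{3-n}$ with $n\in\{1,2\}$. If $f$ has Fourier support in $\{|\xi|\leq R\}$ and $1\leq r<\infty$, then
\begin{equation}\label{e.slice}
\sup_{x'}\|f(x',\cdot)\|_{L^r(\R^{3-n})}\lesssim R^{\frac nr}\|f\|_r.
\end{equation}
Indeed, $f$ equals its convolution in $x'$ with $R^n\chi(R\,\cdot)$ for a fixed Schwartz function $\chi$, and \eqref{e.slice} follows from the inequalities of Minkowski and H\"older.

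\begin{lemma}[Bernstein's inequality with a gain]\label{lem.bernstein}
Let $v\in L^2$ be divergence-free with $\|v\|_{\Bh}\leq B$. Then for every $K$,
$$K^{-1}\|v_K\|_\infty\lesssim B^{\frac23}\big(K^{-2}\|P_K\Gamma v\|_\infty\big)^{\frac13}.$$
\end{lemma}

\begin{proof}
Let $i\in\{1,2,3\}$ and $f:=P_Kv_i$. We integrate $\partial_i|f|^3$ along lines parallel to the $x_i$-axis and use \eqref{e.slice} with $n=r=2$. This gives
$$\|f\|_\infty^3\leq3\|\partial_if\|_\infty\sup\int_\R|f|^2dx_i\lesssim\|P_K\Gamma v\|_\infty K^2\|f\|_2^2\lesssim\|P_K\Gamma v\|_\infty KB^2,$$
where the supremum is over the other two variables. Dividing by $K^3$ proves the lemma.
\end{proof}

The next lemma measures the overlap of two functions that vary slowly in different directions.

\begin{lemma}[transversal products]\label{lem.bilinear}
Let $1<p<2$, $\alpha=3-\frac2p$ and $i\neq j$. Let $f,g\in L^2(\R^3)$ have Fourier support in $\{|\xi|\leq R\}$, with $\partial_if,\partial_jg\in L^p$. Then
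$$\|fg\|_\alpha\lesssim R^{\frac1\alpha}\big(\|f\|_2\|g\|_2\big)^{1-\frac1\alpha}\big(\|\partial_if\|_p\|\partial_jg\|_p\big)^{\frac1\alpha}.$$
\end{lemma}

\begin{proof}
We may take $i=1$ and $j=2$. The functions $f$ and $g$ are smooth and tend to zero at infinity. For fixed $x_3$,
\begin{align*}
\int_{\R^2}|fg|^\alpha dx_1dx_2&\leq\Big(\int_\R\sup_{x_1}|f|^\alpha dx_2\Big)\Big(\int_\R\sup_{x_2}|g|^\alpha dx_1\Big)\\
&\leq\alpha^2F(x_3)G(x_3),
\end{align*}
where
$$F(x_3):=\int_{\R^2}|f|^{\alpha-1}|\partial_1f|\,dx_1dx_2,\qquad G(x_3):=\int_{\R^2}|g|^{\alpha-1}|\partial_2g|\,dx_1dx_2.$$
Since $(\alpha-1)p'=2$, H\"older's inequality gives $\int G\,dx_3\leq\|g\|_2^{\alpha-1}\|\partial_2g\|_p$. The same inequality on each plane, followed by \eqref{e.slice} with $n=1$, gives
$$\sup_{x_3}F\lesssim R^{\frac{\alpha-1}2+\frac1p}\|f\|_2^{\alpha-1}\|\partial_1f\|_p=R\,\|f\|_2^{\alpha-1}\|\partial_1f\|_p.$$
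Integrating $FG$ in $x_3$ completes the proof.
\end{proof}

\appendix

\section{Embeddings}
For $1<r<s\leq\infty$, Bernstein's inequality gives $L^r\subset\dot B^{3/s-3/r}_{s,\infty}$. Real interpolation in $r$, see \cite{BL}, then yields
\begin{equation}\label{e.embed}
\|f\|_{\dot B^{3/s-3/r}_{s,q}}\leq C(r,s)\|f\|_{L^{r,q}},\qquad1\leq q\leq\infty.
\end{equation}
We also use, for $f\in L^2(\R^3)$, the inequalities
\begin{equation}\label{e.weak}
\|f\|^3_{L^{3,\infty}}\lesssim\|f\|_{\dot B^{-1}_{\infty,\infty}}\|f\|^2_{\Bh}\lesssim\|f\|^3_{\Bh}.
\end{equation}
For the first one, let $\lambda>0$ and choose $N$ comparable to $\lambda/\|f\|_{\dot B^{-1}_{\infty,\infty}}$ such that $\|P_{\leq N}f\|_\infty\leq\lambda/2$. Then
$$|\{|f|>\lambda\}|\leq4\lambda^{-2}\|P_{>N}f\|_2^2\lesssim\lambda^{-2}N^{-1}\|f\|^2_{\Bh}.$$
The second one is Bernstein's inequality.

\section{The estimates of Barker and Prange}
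We quote two results of \cite{BP} for classical solutions. These are smooth solutions with sufficient decay in the sense of that paper. The exponents are those of its arXiv version, and their values play no role here.

The first result is the $L^\infty$ bound in the main Type I proposition of \cite[Section 2]{BP}, evaluated at the final time and translated in space.\footnote{That proposition also bounds from below the distance to the final time at which the vorticity can concentrate. Its $L^\infty$ bound needs no concentration hypothesis. It comes from local smoothing at a time when, by that lower bound, concentration is impossible; see Step 4 of its proof.}

\begin{proposition}[\cite{BP}]\label{prop.BP}
There are universal constants $L_0,C_*\geq1$ such that the following is true for $L\geq L_0$. Let $u$ be a classical solution to \eqref{e.nse} on $[0,t]$ with $\|u\|_{L^\infty(0,t;L^{3,\infty})}\leq L$, and let $R=\exp(L^{1023})t^{1/2}$. Then for every $x_0\in\R^3$,
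\begin{equation}\label{e.BP}
t^{\frac12}|u(x_0,t)|\leq C_*L^{352}\exp\bigg(\exp(\exp(L^{1024}))\int_{B_{x_0}(R)}|u(x,t)|^3dx\bigg).
\end{equation}
\end{proposition}

The second result is the first proposition of \cite[Section 4]{BP}. It is used only in Section \ref{sec.further}.

\begin{proposition}[\cite{BP}]\label{prop.BPfinal}
After increasing $L_0$ if necessary, the following is true for $L\geq L_0$. Let $u$ be a classical solution to \eqref{e.nse} on $[0,T^*)$ with $\|u\|_{L^\infty(0,T^*;L^{3,\infty})}\leq L$. If
$$\limsup_{r\to0}\|u(\cdot,T^*)\|_{L^{3,\infty}(B_{x_0}(r))}\leq\exp(-\exp(L^{1023})),$$
then $u$ is bounded in a backward parabolic neighbourhood of $(x_0,T^*)$.
\end{proposition}

\end{document}
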